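\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbf E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sF}{\mathsf F}
\newcommand{\sT}{\mathsf T}
\newcommand{\st}{\mathsf t}
\newcommand{\sr}{\mathsf r}
\newcommand{\bo}{\mathrm B}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}
\newcommand{\inn}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
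\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{hyp}{Hypothesis}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{On quantum diffusion at all polynomial time scales for Poisson distributed random Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider Schr\"odinger operators in dimensions two and three with impurities at the points of a Poisson process, either at weak coupling or at low density (the quantum Lorentz gas). We prove that the position distribution of the particle converges in probability to a superposition of heat kernels, on every time scale which is a power, larger than one, of the mean free time. The proof shows that the linear Boltzmann equation approximates products of two resolvents in operator norm, for individual realizations and almost down to the level spacing. As a further application we obtain a local law for the density of states and nearly optimal delocalization of eigenfunctions in boxes of any polynomial size.
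\end{abstract}

\section{Introduction}

A quantum particle in an amorphous medium is commonly modelled by a Schr\"odinger operator with impurities of strength $\lambda$ at the points of a Poisson process of intensity $\varrho$. For repulsive impurities localization is known at the bottom of the spectrum \cite{GHK07}. At positive energies and small disorder the particle is scattered at a rate of order $\eps=\varrho\lambda^2$, and after many collisions it is expected to diffuse. To prove this one has to control times $t\gg\eps^{-1}$, or resolvents at a distance $\eta\ll\eps$ from the spectrum.

Fischer, Hasler and Koberstein \cite{FHK26} expand the averaged trace of the resolvent of this model to all orders in $\lambda$, for $\eta=\lambda^{2-\beta}$ with $\beta>0$. They ask how far renormalization and an analysis of crossing graphs could improve their expansion. At the kinetic scale $t\sim\eps^{-1}$ the linear Boltzmann equation was derived in \cite{Spo77,EY00} for weak coupling and in \cite{EE05} for low density. Erd\H{o}s, Salmhofer and Yau \cite{ESY08,ESY07} passed this scale for the weakly coupled Poisson model in $d\geq3$. They obtained the heat equation, in expectation, at times $\eps^{-1-\alpha}$ for small $\alpha>0$. Hern\'andez \cite{Her24} found a different approach to continuum models which includes $d=2$, again for small $\alpha$. At low density we know of no result beyond the kinetic scale. For the classical Lorentz gas see \cite{LT20}.

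In this paper we prove diffusion at times $\eps^{-1-\alpha}$ for \emph{every} $\alpha>0$, in $d=2,3$, both at weak coupling and at low density. The convergence holds in probability and without a time average. At low density the impurities may be arbitrarily strong, and the diffusion constant is given by their full quantum cross section. The result is a first application of a theorem about resolvents. It says that the product of two resolvents is close in operator norm to the resolvent of the Boltzmann operator, for $\eta$ as small as any power of $\eps$. As a second application we show that in boxes of any polynomial size the density of states is close to the free one almost down to the level spacing, and that the eigenfunctions are completely delocalized.

We do not expand in graphs. We insert the impurities one at a time, and move the spectral parameter so that the resolvent is nearly a martingale. Such characteristic flows come from random matrix theory \cite{SW19}, and they are the basis of the work on band matrices in \cite{YY25,DYYY25}. Let us mention related results on the lattice. Black, Drogin and Hern\'andez \cite{BDH25} proved time-averaged diffusion for a bounded range of $\alpha$, and identified fourth moments of rows of the resolvent as the quantity which governs concentration; see also \cite{Fu26}. The preprint \cite{Ope26a} establishes absolutely continuous spectrum for weak uniformly distributed disorder on $\Z^d$, $d\geq3$, and \cite{Ope26b} establishes pure point spectrum on $\Z^2$. The proof in \cite{Ope26a} propagates three controls: the entrywise square of the resolvent, fourth moments of its rows, and the Dirichlet form given by the Ward identity. Our quantities $\cH$, $Y_x$ and $\cE$ below are continuum counterparts of these.

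The lattice arguments use that an impurity has rank one, so that the self-energy is diagonal and a collision erases the direction of motion. Neither is true here. We therefore follow an operator on integral kernels, which solves a non-selfadjoint Riccati equation, in a norm which records conservation of mass on both sides. At low density there is a second difficulty: each impurity changes the resolvent by order one, so the resolvent is not close to a deterministic operator. We deal with this by following a filtered resolvent, from which the local multiple scattering has been removed.

The paper is organized as follows. Section \ref{sec:model} contains the model and the main results. The two applications are derived in Sections \ref{sec:diff} and \ref{sec:dos}. Sections \ref{sec:boltz} and \ref{sec:local} contain deterministic estimates. The flow is introduced in Section \ref{sec:flow}. Products of resolvents are estimated in Section \ref{sec:products} and single resolvents in Section \ref{sec:single}, which completes the proof. The appendices contain a martingale inequality and estimates of the free resolvent.

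\section{Model and Statements of Main Results}\label{sec:model}

Let $d\in\{2,3\}$ and let $B\in C_c^\infty(\R^d)$ be real, radial and not identically zero. Let $\{y_j\}$ be a Poisson process of intensity $\varrho$. Let $\{v_j\}$ be i.i.d.\ real weights, independent of the points, with law $\mathbf P_v\neq\delta_0$. We set
\[
H=-\Delta+V,\qquad V=\lambda\sum_jv_jB(\cdot-y_j),\qquad \eps=\varrho\lambda^2 .
\]
The following is assumed throughout.

\begin{hyp}
We are in one of two regimes.
\begin{itemize}
\item[\rm(W)] Weak coupling: $\varrho=1$, $\lambda\downarrow0$, and all moments of $\mathbf P_v$ are finite.
\item[\rm(D)] Low density: $\lambda=1$, $\varrho\downarrow0$, and $\mathbf P_v$ has compact support.
\end{itemize}
\end{hyp}

The weights need not be centred, and they may be constant. Almost surely $V$ grows at most linearly, so $H$ is essentially self-adjoint on $C_c^\infty(\R^d)$ by the Faris--Lavine theorem \cite{RS75}. For $L\in\N$ let $H_L$ be the corresponding operator on the torus $\Lambda_L=\R^d/L\Z^d$, and let $\Lambda_L^*=\frac{2\pi}L\Z^d$.

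We first introduce the scattering data of one impurity. Let $E=\kappa^2$ with $\kappa>0$, let $M(z)=(-\Delta-z)^{-1}$, and let $M_+=M(E+i0)$ on $\R^d$. We write $d\omega$ for the normalized measure on the unit sphere $S$, and $e_\omega(x)=e^{i\kappa\omega\cdot x}$. The kernel of $\im M_+$ is $m(x-y)$, where
\[
m=m_0\int_Se_\omega\,d\omega,\qquad m_0=\tfrac14\ \ (d=2),\qquad m_0=\tfrac{\kappa}{4\pi}\ \ (d=3).
\]
Thus $m_0/\pi$ is the free density of states. We define
\[
b_v=\lambda v\,1_{\{|v|\leq\eps^{-1/10}\}}B,\qquad \st_v=b_v(1+M_+b_v)^{-1}\quad\text{in }L^2(\supp B).
\]
The cutoff matters only in (W), and the inverse exists by Lemma \ref{lem:cluster}. The collision kernel, the collision rate $2\gamma$ and the diffusion constant are
\begin{gather*}
\sigma(\omega,\omega')=2m_0\varrho\,\E_v|\inn{e_\omega,\st_ve_{\omega'}}|^2,\qquad 2\gamma=\int_S\sigma(\omega,\omega')\,d\omega',\\
D=\frac{4E}{d}\Big(\int_S\sigma(\omega,\omega')(1-\omega\cdot\omega')\,d\omega'\Big)^{-1}.
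\end{gather*}
Since $B$ is radial, $\sigma$ depends only on $\omega\cdot\omega'$. Let $P$ be the symmetric Markov operator on $L^2(S)$ with kernel $\sigma/2\gamma$, and let $p_0$ be the projection onto the constants.

\begin{lemma}\label{lem:gap}
Let $I\subset(0,\infty)$ be compact. There are $c>0$ and $\mu<1$ such that $c\eps\leq\gamma\leq\eps/c$ and $\|P-p_0\|\leq\mu$ for $E\in I$ and small $\eps$. Moreover $\eps D$ converges uniformly on $I$ to a positive continuous function $D_0(E)$.
\end{lemma}

\begin{proof}
In (W) the kernel $\sigma/\eps$ converges uniformly to $2m_0\,\E v^2\,|\inn{e_\omega,Be_{\omega'}}|^2$. In (D) it is independent of $\eps$ for small $\eps$. The amplitudes are continuous in $E$ and real analytic in $(\omega,\omega')$. They do not vanish identically. In (W) this holds because $\hat B$ is entire. In (D) we use that a potential in $C_c^\infty$ whose scattering amplitude vanishes at one positive energy is zero; see \cite{Nov88} for $d=3$ and \cite{Buk08} for $d=2$. So the limiting kernel is positive almost everywhere, and the claims follow from the Perron--Frobenius theorem and compactness.
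\end{proof}

We can now state the first main result. Let $\mu_\psi$ be the spectral measure of $-\Delta$ in the state $\psi$.

\begin{theorem}\label{thm:diff}
Let $\alpha>0$, $T>0$, and let $\psi\in L^2(\R^d)$ be normalized. Put $t=\eps^{-1-\alpha}T$. Then for every bounded continuous function $\varphi$, as $\eps\downarrow0$,
\[
\int_{\R^d}\varphi(\eps^{1+\alpha/2}x)\,|e^{-itH}\psi(x)|^2dx\ \longrightarrow\ \int_0^\infty\!\!\int_{\R^d}\varphi(X)\,\frac{e^{-X^2/4D_0(E)T}}{(4\pi D_0(E)T)^{d/2}}\,dX\,\mu_\psi(dE)
\]
in probability.
\end{theorem}

The proof of Theorem \ref{thm:diff} is given in Section \ref{sec:diff}. It rests on the second main result, for which we need some notation. Let $\chi_x$, $x\in\Z^d/L\Z^d$, be the indicator functions of the unit cubes of $\Lambda_L$. For operators $\|\cdot\|_2$ denotes the Hilbert--Schmidt norm, and
\[
|A|_{xy}=\|\chi_xA\chi_y\|_2 .
\]
Fix $r_0>\operatorname{diam}\supp B$ and let $\mathbb B=\{|r|\leq r_0\}$. Let $\cX$ be the Hilbert space of Hilbert--Schmidt operators on $L^2(\Lambda_L)$ whose kernels vanish for $|x-y|>r_0$. We denote the orthogonal projection onto $\cX$ by $A\mapsto A^\flat$. For $G=(H_L-E-i\eta)^{-1}$ the main object of interest is
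\begin{equation}\label{eq:T}
\cT:\cX\to\cX,\qquad \cT X=(\eta\,G^*XG)^\flat .
\end{equation}
We identify $\cX$ with $L^2(\Lambda_L)\otimes L^2(\mathbb B)$ by writing kernels as $X(x+\frac r2,x-\frac r2)$. A translation invariant operator on $\cX$ is then given by its fibres at $k\in\Lambda_L^*$, which act on $L^2(\mathbb B)$. Define $J:L^2(\mathbb B)\to L^2(S)$ by $JX(\omega)=\int\overline{e_\omega(r)}X(r)\,dr$. Let $\cT^\bo$ be the operator with fibres
\[
\cT^\bo(k)=m_0J^*\sr(k)J,\qquad \sr(k)=\eta\big(\eta+\gamma(1-P)-i\kappa\,\omega\cdot k\big)^{-1}.
\]
Here $\sr(k)$ is the normalized resolvent of the linear Boltzmann operator with velocity $2\kappa\omega$ and collision kernel $\sigma$.

\begin{theorem}\label{thm:main}
Let $I\subset(0,\infty)$ be a compact interval, $N\geq2$, $0<a\leq10^{-3}$, and put $\delta=\eps^a$. There exist $C$ and $\eps_0>0$ with the following property. Let
\[
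\eps\leq\eps_0,\qquad \eps^{-2}\leq L\leq\eps^{-N},\qquad E\in I,\qquad \delta^{-4}L^{-d}\leq\eta\leq\eps .
\]
Then the following holds with probability at least $1-\eps^N$.
\begin{enumerate}[\rm(a)]
\item $\|V\|_\infty\leq C$ and $|G|_{xy}\leq C$ for all $x,y$.
\item $\|\cT-\cT^\bo\|\leq\delta^{1/2}$.
\item For $f(x)=e^{ik\cdot x}$ with $k\in\Lambda_L^*$ and $|k|\leq\eps^{1/2}$,
\begin{align}
\big\|(\eta\,G^*fG)^\flat-f\otimes m_0J^*\sr(k)1\big\|_2&\leq C\delta^{1/2}L^{d/2},\label{eq:c1}\\
\big|L^{-d}\eta\tr(\bar fG^*fG)-m_0\inn{1,\sr(k)1}\big|&\leq C\delta^{1/2}.\label{eq:c2}
\end{align}
\end{enumerate}
\end{theorem}

The proof of Theorem \ref{thm:main} occupies Sections \ref{sec:boltz}--\ref{sec:single}.

\begin{remark}
The threshold $\eps_0$ depends on $N$. We do not determine the spectral type at fixed $\eps$, as \cite{Ope26a,Ope26b} do on the lattice. This would require control of the rare regions which occur at superpolynomial distances. In $d=2$ diffusion is expected to end at times of order $e^{c/\eps}$.
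\end{remark}

\section{Diffusive Limit}\label{sec:diff}

\begin{proof}[Proof of Theorem \ref{thm:diff}]
By density we may assume $\psi\in C_c^\infty$, and we choose $r_0>\operatorname{diam}\supp\psi$. Both sides are integrals of $\varphi$ against probability measures, so it suffices to prove convergence in $L^1(\mathbf P)$ for $\varphi(X)=e^{i\xi\cdot X}$.

\smallskip\noindent\underline{STEP 1:} We pass to the torus. Let $L=\lceil\eps^{-3-2\alpha}\rceil$ and build $H_L$ from the points in $[-L/2,L/2)^d$. We use Theorem \ref{thm:main} with large $N$, and work on the translation invariant event $\|V\|_\infty\leq C$. There $\psi_t=e^{-itH_L}\psi$ is bounded in $H^1$ uniformly in $t$. Let $h$ be a smooth cutoff to a ball of radius $L^{1/2}$. Duhamel's formula gives $\|e^{-itH}\psi-h\psi_t\|\leq CtL^{-1/2}\to0$. Let $k\in\Lambda_L^*$ be nearest to $\eps^{1+\alpha/2}\xi$ and let $f=e^{ik\cdot x}$. It remains to show that
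\[
\Phi_\eps(T)=\inn{\psi_t,f\psi_t}-\int e^{-D_0(E)\xi^2T}\mu_\psi(dE),\qquad t=\eps^{-1-\alpha}T,
\]
tends to zero in $L^1(\mathbf P)$.

\smallskip\noindent\underline{STEP 2:} We consider time averages. Fix $u>0$ and let $2\eta=\eps^{1+\alpha}u$. Let $X$ be the operator inside the norm in \eqref{eq:c1}, and let $\psi^y$ be the translates of $\psi$. Then $\int|\inn{\psi^y,X\psi^y}|^2dy\leq C\|X\|_2^2$, and the joint law of $|\inn{\psi^y,X\psi^y}|$ and $\|X\|_2$ does not depend on $y$. Also $|\inn{\psi,X\psi}|\leq C/\eta$. Hence $\E|\inn{\psi,X\psi}|\to0$. By Lemma \ref{lem:boltz}(c) below and $\inn{\psi,\im M_+\psi}=\pi\mu_\psi'(E)$ we obtain
\begin{equation}\label{eq:abel}
\frac\eta\pi\inn{G\psi,fG\psi}\longrightarrow\frac{u}{u+D_0(E)\xi^2}\,\mu_\psi'(E)\quad\text{in }L^1(\mathbf P),
\end{equation}
uniformly for $E\in I$. The left side is dominated by its value for $\xi=0$, which has integral one over $\R$. Since $\mu_\psi(I)$ can be taken close to one, we may integrate \eqref{eq:abel} over $E\in\R$. By Plancherel's theorem the result is $\int_0^\infty e^{-uT}\Phi_\eps(T)\,dT\to0$. The exponentials span a dense subspace of $L^1(0,\infty)$ and $|\Phi_\eps|\leq2$. So the mean of $\Phi_\eps$ over any fixed interval $[T,T+T']$ tends to zero in $L^1(\mathbf P)$.

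\smallskip\noindent\underline{STEP 3:} We remove the average. Let now $\eta=\eps^{1+\alpha}/T'$ and $0\leq t'\leq1/\eta$. For eigenvalues $E_i\in\R$ and $E_j\in I$ of $H_L$ we have
\[
|e^{-it'E_i}-e^{-it'E_j}|^2\leq C\eta\int_I\Big|\frac1{E_i-E-i\eta}-\frac1{E_j-E-i\eta}\Big|^2dE .
\]
Hence $\|[e^{-it'H_L},f]1_I(H_L)\|_2^2\leq C\eta\int_I\|[f,G]\|_2^2\,dE$. Expand the square and use \eqref{eq:c2} for $k$ and for $0$. With Lemma \ref{lem:boltz}(c), the expectation of the right side is at most $C_IL^d(T'+o(1))$. Since $\int\|A\psi^y\|^2dy\leq\|\psi\|_1^2\|A\|_2^2$, translation invariance gives
\[
\E\big|\inn{\psi_{t+t'},f\psi_{t+t'}}-\inn{\psi_t,f\psi_t}\big|\leq C_I(T'+o(1))^{1/2}+2\,\E\|(1-1_I(H_L))\psi\| .
\]
By \eqref{eq:abel} with $\xi=0$, the upper limit of the last term is at most $2\mu_\psi(\R\setminus I)^{1/2}$. We choose first $I$ large and then $T'$ small. Together with Step 2 this proves the claim.
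\end{proof}

\section{Estimates of the Density of States and of Eigenfunctions}\label{sec:dos}

The normalized trace in the next corollary is the quantity whose expectation is expanded in \cite{FHK26}. We obtain only its leading term, but for individual realizations and almost down to the level spacing $L^{-d}$.

\begin{corollary}
Let $I$, $N$, $\delta$, $L$, $E$, $\eta$ be as in Theorem \ref{thm:main}. For small $\eps$ each of the following holds with probability at least $1-\eps^N$.
\begin{enumerate}[\rm(a)]
\item $|L^{-d}\tr\im(H_L-E-i\eta)^{-1}-m_0|\leq C\delta^{1/2}$.
\item Every normalized eigenfunction $\phi$ of $H_L$ with eigenvalue in $I$ satisfies $\|\phi\|_\infty^2\leq C\delta^{-4}L^{-d}$.
\item Every normalized eigenfunction $\phi$ of $H$ on $\R^d$ with eigenvalue in $I$ satisfies $|\phi(x)|^2\leq C/L$ for $|x|\leq L/8$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (a) is \eqref{eq:c2} for $k=0$. For the other parts apply Theorem \ref{thm:main}(a), with larger $N$, to a grid of energies in $I$ of spacing $\eta$. It gives $\|\chi_xG\|^2=\eta^{-1}\|\chi_x\im G\chi_x\|\leq C/\eta$, and hence
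\[
\|\chi_x\phi'\|\leq C\eta^{-1/2}\|(H_L-E-i\eta)\phi'\|
\]
for all $\phi'\in H^2(\Lambda_L)$. For (b) take $\phi'=\phi$ and $\eta=\delta^{-4}L^{-d}$. For (c) take $\eta=1/L$ and $\phi'=h\phi$, with a smooth cutoff $h$ on the scale $L$. Elliptic regularity turns the local $L^2$ bounds into pointwise bounds.
\end{proof}

\section{Bounds on the Boltzmann Resolvent}\label{sec:boltz}

We begin the proof of Theorem \ref{thm:main}. From now on $\eps$ is small, and constants may depend on $B$, $\mathbf P_v$, $I$, $N$, $a$ and $r_0$. We denote the number $\eta$ of the theorem by $\eta_*$. A bar denotes complex conjugation of kernels. Resolvents and $T$-matrices are complex symmetric, so that $\bar G=G^*$.

Let $\st_{y,v}$ be the translate of $\st_v$ by $y$, and define
\[
\Sigma=-\varrho\int_{\Lambda_L}\E_v\st_{y,v}\,dy,\qquad \Gamma=\frac{\im\Sigma}\gamma,\qquad \cS X=\frac\varrho\gamma\int_{\Lambda_L}\E_v\,\st_{y,v}^*X\st_{y,v}\,dy .
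\]
The operator $\Sigma$ is a radial Fourier multiplier. Let $\theta$ be its value at $p^2=E$. The optical theorem $\im\st_v=-\st_v^*(\im M_+)\st_v$ gives $\im\theta=\gamma$ and $\Gamma=\cS(1\otimes m)\in\cX$. The first term of $\st_v=b_v-b_vM_+\st_v$ contributes a constant to the symbol. The second contributes a function which is $O(\eps)$ together with its gradient. Hence
\begin{equation}\label{eq:symbol}
|\theta|\leq C\eps^{1/2},\qquad |\Sigma(p)-\theta|\leq C\gamma\min\{1,|p^2-E|\}.
\end{equation}
The operator $\cS$ is bounded on $\cX$ and of finite range, so $\|\cS(k)-\cS(0)\|\leq C|k|$. By definition $m_0J\cS(0)J^*=P$.

For $s\geq0$ we put
\[
\eta_0=\eta_*+\gamma,\qquad \eta_s=e^{-s}\eta_0,\qquad \ell_s=e^{s/2}\kappa/\eta_0,\qquad s_*=\log(\eta_0/\eta_*).
\]
Then $\eta_s\ell_s^2$ is of order $\eps^{-1}$ and $s_*\leq C|\log\eps|$. Define
\[
\sr_s(k)=e^{-s}\big(1-i\ell_0\,\omega\cdot k-(1-e^{-s})P\big)^{-1},\qquad \cT_s^\bo=m_0J^*\sr_sJ,\qquad \cK_s^\bo=\cT_s^\bo\cS(0),
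\]
and $\cN_s^\bo=1-\cK_s^\bo$. At $s=s_*$ we recover $\sr$ and $\cT^\bo$. From $\partial_s\sr_s=-\sr_s+\sr_sP\sr_s$ we find
\[
\partial_s\cT^\bo=(\cK^\bo-1)\cT^\bo,\qquad \partial_s\cN^\bo=\cN^\bo-(\cN^\bo)^2 .
\]
The operator $\Theta_{s,s'}=1+(e^{s-s'}-1)\cK_s^\bo$ satisfies $\partial_s\Theta=\cK^\bo_s\Theta=\Theta\cK_s^\bo$. So the linearization $\partial_s\cD=\cD-\cN^\bo\cD-\cD\cN^\bo$ of the second equation has the propagator
\[
\mathcal P_{s,s'}\cD=e^{-(s-s')}\,\Theta_{s,s'}\cD\,\Theta_{s,s'} .
\]
This grows like $e^{s-s'}$ in operator norm, because of the conserved mode at $k=0$. We therefore use a weighted norm. In each fibre let $\iota:\mathbb C\to L^2(\mathbb B)$ be multiplication by $m=m_0J^*1$, and let
\[
\varpi X=\inn{1,J\cS(0)X}=m_0^{-1}\int\Gamma(r)X(r)\,dr .
\]
Then $\varpi\iota=1$. We set
\[
w_s(k)=\min\{1,\ell_s|k|\},\qquad W_s=w_s\,\iota\varpi+(1-\iota\varpi),
\]
and $\tn{\cD}_s=\inf\{\|\cD'\|:\cD=W_s\cD'W_s\}$ for operators $\cD$ on $\cX$. Up to constants this norm is submultiplicative and dominates the operator norm. Norms with $|s-s'|\leq1$ are equivalent.

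\begin{lemma}\label{lem:boltz}
For $0\leq s'\leq s$ the following holds.
\begin{enumerate}[\rm(a)]
\item $\|\cT_s^\bo(k)\|\leq C(1+\ell_s|k|)^{-1/2}$.
\item $\tn{\cN_s^\bo}_s\leq C$ and $\tn{\mathcal P_{s,s'}\cD}_s\leq C\tn{\cD}_{s'}$.
\item If $\eta_*/\eps\to0$ and $Dk^2/\eta_*$ stays bounded, then $\sr(k)1-2\eta_*/(2\eta_*+Dk^2)\to0$ in $L^2(S)$, uniformly for $E\in I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q=\ell_0|k|$, and suppose first that $q\geq1$. The function $\sr_0$ has modulus at most one and $L^2(S)$-norm at most $\min\{1-c,Cq^{-1/2}\}$. With Lemma \ref{lem:gap} this gives $\|P\sr_0\|\leq1-c'$. Also $\|J^*\sr_0\|\leq Cq^{-1/2}$, since $J^*$ has a bounded kernel. From $\sr_s=e^{-s}\sr_0(1-(1-e^{-s})P\sr_0)^{-1}$ we get $\|\cT_s^\bo(k)\|\leq Ce^{-s}q^{-1/2}$. As $W_s=1$ in these fibres, (a) and (b) follow.

Now let $q\leq1$. We split $L^2(S)$ into the constants, labelled $0$, and their complement, labelled $\perp$. The $\perp\perp$ block $\mathsf L$ of $1-i\ell_0\omega\cdot k-(1-e^{-s})P$ has real part at least $1-\mu$ and norm at most $3$. The Schur complement is $e^{-s}+d_s$, where
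\[
d_s=\ell_0^2\inn{\omega\cdot k,\mathsf L^{-1}\omega\cdot k},\qquad cq^2\leq\re d_s\leq|d_s|\leq Cq^2 .
\]
With $h_s=e^{-s}+q^2$ we conclude that
\begin{equation}\label{eq:schur}
(\sr_s)_{00}=\frac{e^{-s}}{e^{-s}+d_s},\qquad \|(\sr_s)_{0\perp}\|+\|(\sr_s)_{\perp0}\|\leq\frac{Ce^{-s}q}{h_s},\qquad \|(\sr_s)_{\perp\perp}\|\leq Ce^{-s}.
\end{equation}
This proves (a). In the situation of (c) we have $q\to0$ and $e^{s_*}d_{s_*}=(1+o(1))Dk^2/2\eta_*$, which proves (c).

For (b) note that $w_s$ is comparable to $qh_s^{-1/2}$. By \eqref{eq:schur},
\[
\cN_s^\bo\iota=m_0J^*(1-\sr_s)1=O(w_s),\qquad \varpi\cN_s^\bo=O(w_s),\qquad \varpi\cN_s^\bo\iota=1-(\sr_s)_{00}=O(w_s^2).
\]
This is the first claim. Let $\mathsf w_s=w_sp_0+1-p_0$. Then $W_sJ^*=J^*\mathsf w_s$ and $J\cS(0)W_s=\mathsf w_sJ\cS(0)$. By \eqref{eq:schur} the $00$ block of $e^{s-s'}\mathsf w_s^{-1}\sr_s\mathsf w_{s'}$ is bounded by $Ce^{-s'}(h_sh_{s'})^{-1/2}$, and the other blocks by $Ce^{-s'}h_s^{-1/2}$. Both bounds are at most $Ce^{(s-s')/2}$. Since $w_{s'}\leq w_s$, we obtain $\Theta_{s,s'}W_{s'}=W_s\Theta'$ with $\|\Theta'\|\leq Ce^{(s-s')/2}$. This is also true at $k=0$, where $\sr_s$ is block diagonal. The product $W_{s'}\Theta_{s,s'}$ is treated in the same way, and (b) follows.
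\end{proof}

\section{Local Structure of the Resolvent}\label{sec:local}

We replace $v_j$ by $v_j1_{\{|v_j|\leq\eps^{-1/10}\}}$, and introduce the lengths
\[
R=\delta^{-4},\qquad R'=R^{10}\leq\eps^{-1/25}.
\]
In (W) we call a configuration \emph{regular} if every unit cube contains at most $\eps^{-1/20}$ points. Then $\|V\|_\infty\leq\eps^{1/3}$. In (D) we call it regular if every ball of radius $R'^2$ contains at most $n_0$ points. We fix $n_0=n_0(N)$ so large that, with probability at least $1-\eps^{N+1}$, the configuration is regular and no weight has been changed.

In (D) let $\cZ$ be the $R$-neighbourhood of the points $y_j$, and call a point \emph{free} if its distance from them is at least $R/2$. In (W) let $\cZ=\emptyset$ and call every point free. We put $\cZ_y=\cZ\cup\{x:|x-y|\leq R\}$, and write $1_y$ for the indicator function of $y+\supp B$.

Let $\|A\|_{\rm row}=\max_x\sum_y\|\chi_xA\chi_y\|$. We call an operator $Y$ \emph{local} if $\chi_xY\chi_y=0$ for $|x-y|>C$, and then put $\|Y\|_*^2=\sum_{x,y}\|\chi_xY\chi_y\|^2$. We have $\|X\|_*\leq\|X\|_2$ for $X\in\cX$. For a function $f$ with frequencies $|k|\leq1$ we have $\|f\|_*\leq C\|f\|_2$, where $\|f\|_2$ is the $L^2$-norm.

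\begin{lemma}\label{lem:cluster}
Fix $n\in\N$ and $v_*>0$. For $b_j=v_jB(\cdot-y_j)$ consider the operator matrix $(\delta_{ij}+1_{y_i}M(\zeta)b_j)_{i,j\leq n}$ on $\bigoplus_jL^2(y_j+\supp B)$. Its inverse is bounded uniformly for $y_j\in\R^d$, $|v_j|\leq v_*$, $\re\zeta\in I$ and $0\leq\im\zeta\leq1$.
\end{lemma}

\begin{proof}
Each such matrix is the identity plus a compact operator. A null vector gives a solution of $(-\Delta+\sum_jb_j-\zeta)\phi=0$ which is square integrable if $\im\zeta>0$ and outgoing if $\im\zeta=0$. It vanishes by self-adjointness in the first case, and by Rellich's theorem and unique continuation in the second. So each matrix is invertible. Translate all summands to the origin. Every sequence of parameters has a subsequence along which $v_j$ and $\zeta$ converge and each $y_i-y_j$ converges or tends to infinity. Along it the matrices converge in norm to a direct sum of matrices of the same type. This gives uniformity.
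\end{proof}

For $r\in\{R,R'\}$ let $M^r=M(E+i/r)$ on the torus, and let $G^r=(H_L-E-i/r)^{-1}$.

\begin{lemma}\label{lem:A}
Consider a regular configuration, possibly with one additional impurity. Then $G^r=A^rM^r=M^r(A^r)^T$ with $\|A^r\|_{\rm row}+\|M^rV\|_{\rm row}\leq C$. If $x$ is within bounded distance of a free point, then $\sum_y\|\chi_x(A^R-1)\chi_y\|\leq C\delta^2$.
\end{lemma}

\begin{proof}
We have $A^r=(1+M^rV)^{-1}$, and we use the kernel bound \eqref{eq:free}. In (W) it gives $\|M^rV\|_{\rm row}\leq Cr^2\eps^{1/3}\leq\delta^2$. In (D) it gives $\|M^rV\|_{\rm row}\leq C$. Let $\mathcal I\phi=(1_{y_j}\phi)_j$ and $b=\bigoplus_jb_j$. Then
\[
A^r=1-M^r\mathcal I^*b\,(1+\mathcal IM^r\mathcal I^*b)^{-1}\mathcal I .
\]
Join impurities whose distance is at most $R'^{3/2}$. Each connected component has at most $n_0+1$ points. The entries of $\mathcal IM^r\mathcal I^*$ between different components, and the effect of periodization, are smaller than any power of $\eps$. By Lemma \ref{lem:cluster} the inverse has bounded row sums. The row sums of $M^r\mathcal I^*$ are bounded, and near a free point they are $O(R^{-1/2})$.
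\end{proof}

In the rest of this section the configuration is regular, and $G=(H_L-z)^{-1}$ with $|z-E|\leq C\eps^{1/2}$ and $0<\eta=\im z\leq C\eps$. We define
\[
\Omega=(z-E-i/R')\,G^{R'},\qquad \|Z\|_\Omega=\|Z\Omega\|+\|\Omega Z\|+\eps^{1/4}\|Z\| .
\]
The operator $\Omega$ is normal with $\|\Omega\|\leq2$, so $\|Z^*\|_\Omega=\|Z\|_\Omega\leq5\|Z\|$. One may think of $\Omega$ as a projection onto the energy shell. We also define the filter and the filtered resolvent
\[
\sF=-iR^{-1}M^R=1-M^R(-\Delta-E),\qquad U=\sF G\sF .
\]

\begin{lemma}\label{lem:negl}
Each of the operators $Z=1_{\cZ}$, $1_{\cZ_y}$, $1-\sF$, $(\Sigma-\theta)/\gamma$ and $\Gamma-1$ satisfies $\|Z\|_\Omega\leq C\delta^2$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:A} and the Schur test $\|1_{\cZ_y}G^{R'}1_{\cZ_y}\|\leq CR^d$. Since $|G^{R'}|^2=R'\im G^{R'}$, we get $\|1_{\cZ_y}\Omega\|^2\leq CR^d/R'\leq R^{-6}$. Hence $\|V\Omega\|\leq CR^{-3}$ in both regimes, and therefore $\|(-\Delta-E)\Omega\|\leq CR^{-3}$. Now use $\|M^R\|\leq R$ and \eqref{eq:symbol}.
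\end{proof}

Adding an impurity $b=b_v(\cdot-y)$ changes the resolvent by
\[
\Delta G=-G\sT G,\qquad \sT=\sT_{y,v}=b(1+Gb)^{-1}.
\]
From here on, $\Delta$ in front of a random quantity denotes this change. The next lemma shows that smallness of $U$ controls $G$.

\begin{lemma}\label{lem:local}
Suppose $|U|_{xy}\leq\delta$ for all $x,y$. Then the following holds.
\begin{enumerate}[\rm(a)]
\item $|G|_{xy}\leq C$ and $|\sF G|_{xy}\leq C\delta$. If the cube $x$ contains a free point and $|x-y|\geq R/4$, then $|G|_{xy}\leq C\delta$.
\item Let $\chi$ be the indicator function of a set within bounded distance of a free point. Then $\|\chi(G-M_+)\chi\|_2\leq C\delta^2+C\|\chi U\chi\|_2$.
\item $\|\sT_{y,v}\|\leq C\|b_v\|_\infty$ and $\|\sT_{y,v}-\st_{y,v}\|_2\leq C\|b_v\|_\infty^2\|1_y(G-M_+)1_y\|_2$.
\item For local $Y$, Hilbert--Schmidt $\Psi$ and bounded $Z$,
\begin{align}
\|GY\|_2&\leq C\eta^{-1/2}\|Y\|_*,&\|(G\Psi)^\flat\|_2&\leq C\eta^{-1/2}\|\Psi\|_2,\label{eq:ward}\\
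\|ZGY\|_2&\leq C\eta^{-1/2}\|Z\|_\Omega\|Y\|_*,&\|ZG\|&\leq C\eta^{-1}\|Z\|_\Omega .\label{eq:shell}
\end{align}
If $f$ has frequencies $|k|\leq1$, then $G_f:=[f,G]$ satisfies
\begin{equation}\label{eq:shellf}
\|(1-\Omega)G_f\|_2\leq CR'\eta^{-1/2}\|\nabla f\|_2 .
\end{equation}
These bounds also hold with the order of the factors reversed, and with $G^*,\Omega^*$ in place of $G,\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $(z-E-i/R)M^R=\vartheta\sF$, where $|\vartheta|\leq2$, and $A=A^R$. The resolvent identity gives
\[
G=AM^R+A(\vartheta\sF M^R+\vartheta^2U)A^T,\qquad \sF G=(\sF M^R+\vartheta U)A^T .
\]
By \eqref{eq:free} all blocks of $\sF M^R$ are $O(R^{-1/2})=O(\delta^2)$. So are the blocks of $M^R$ with $|x-y|\geq R/4$, and those of $M^R-M_+$ near the diagonal. Thus (a) and (b) follow from Lemma \ref{lem:A}.

We also see that $|G-G^R|_{xy}\leq C\delta$. The inverse of $1+1_yG^Rb$ is $1-1_y(H_L+b-E-i/R)^{-1}b$, which is bounded by Lemma \ref{lem:A}. Hence $1+1_yGb$ has a bounded inverse. Together with $\sT-\st=-\sT(G-M_+)\st$ this proves (c).

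The Ward identity $\eta G^*G=\im G$ gives $\|G\chi_x\|^2\leq C/\eta$. We have $G=(1+G(z+1-V))M(-1)$ and $\sum_y|M(-1)|_{yx}\leq C$, as $d\leq3$. Hence also $\|G\chi_x\|_2^2\leq C/\eta$, and \eqref{eq:ward} follows by summing over cubes. In the same way $\|G^{R'}Y\|_2\leq CR'\|Y\|_*$. Now $G=G^{R'}+\Omega G$ and $R'\eta^{1/2}\leq\eps^{1/4}$ give \eqref{eq:shell}. Finally
\[
(1-\Omega)G_f=G^{R'}[H_L,f]\,G,\qquad [H_L,f]\phi=-2\operatorname{div}(\phi\nabla f)+\phi\operatorname{div}\nabla f .
\]
Since $\|G^{R'}\operatorname{div}\|\leq CR'$, the bound \eqref{eq:shellf} follows from \eqref{eq:ward}.
\end{proof}

We note a consequence which lets us apply $\cT$ to multiplication operators. For a bounded function $p$ we have $p\Gamma\in\cX$. Under the assumption of Lemma \ref{lem:local},
\begin{equation}\label{eq:mult}
\begin{split}
\|(\eta\,G^*pG)^\flat-\cT(p\Gamma)\|_2&\leq C\delta\|p\|_*,\\
|\eta\tr(\bar pG^*pG)-\inn{p\Gamma,\cT(p\Gamma)}|&\leq C\delta\|p\|_*^2 .
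\end{split}
\end{equation}
Indeed, let $Z=\Gamma-1$. The blocks of the first difference are bounded by $\eta\|\chi_xG^*p\|_2\|ZG\chi_y\|$. The second difference is bounded by $\eta\|G^*p\|_2\|ZG\Gamma\bar p\|_2+\eta\|\bar pG^*\|_2\|pGZ\|_2$. Now use \eqref{eq:ward}, \eqref{eq:shell} and Lemma \ref{lem:negl}.

\section{Flow in the Intensity}\label{sec:flow}

We give the impurities independent uniform arrival times in $[0,1]$. At time $t$ we keep those which have arrived, and use the spectral parameter $z=E+i\eta_*+(1-t)\theta$. We reparametrize time by $s\in[0,s_*]$ so that $\im z=\eta_s$, and we mostly omit the index $s$. Thus $G$ starts at a free resolvent and ends at the resolvent of Theorem \ref{thm:main}. Impurities arrive with intensity $ds\,d\nu$, where $d\nu=\eta\gamma^{-1}\varrho\,dy\,\mathbf P_v(dv)$. For $h\geq0$,
\begin{equation}\label{eq:rate}
\|b_v\|_\infty\leq C,\qquad \int\|b_v\|_\infty^2\,h(y)\,d\nu\leq C\eta\int h(y)\,dy .
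\end{equation}
The resolvent is the sum of its initial value, a martingale with jumps $\Delta G$, and the time integral of the drift
\begin{equation}\label{eq:driftG}
\eta\,GZG,\qquad Z=-\gamma^{-1}\Big(\varrho\int\E_v\sT_{y,v}\,dy+\theta\Big).
\end{equation}
From now on $Z$ denotes this operator. Besides $U$ and $\cT$ we follow
\[
Y_x=\eta\sum_y|G|_{xy}^4,\qquad \cH X=(\eta\,GXG)^\flat,\qquad \cK=\cT\cS .
\]

The operator $1-\cK$ does not annihilate the conserved mode exactly, so it cannot be compared with $\cN^\bo$ in the norm $\tn\cdot_s$. We modify it by means of commutators. Let $n\leq s<n+1$ with $n\in\N_0$. Let $\cV_n\subset L^2(\Lambda_L)$ be spanned by the frequencies with $\ell_n|k|\leq1$, and put
\[
\|f\|_{(n)}=\ell_n\|\nabla f\|_2=\|w_nf\|_2 .
\]
We regard $\iota$ and $\varpi$ as maps $\cV_n\to\cX$ and $\cX\to\cV_n$, and set $Q=1-\iota\varpi$. Then $W_n=\iota w_n\varpi+Q$. The form
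\[
\{X,X'\}=m_0^{-1}\tr(\bar X\,\cS X')
\]
is bounded on $\cX$. It is Hermitian, and $\cK$ is symmetric for it, because $\bar\st=\st^*$ and $\bar G=G^*$. For a map $\cA:\cV_n\to\cX$ we define $\cA^\dagger$ by $\inn{g,\cA^\dagger X}=\{\cA g,X\}$. Note that $\iota^\dagger=\varpi+O(\eps)$, where $O(\cdot)$ refers to operator norms. For $f,g\in\cV_n$ let
\[
\cA f=(\eta\,G^*G_f)^\flat,\qquad \inn{g,\cE f}=\frac\eta{2m_0}\tr(G_g^*G_f),
\]
and define
\begin{equation}\label{eq:N}
\cN=\iota\cE\varpi-Q\cA\varpi-\iota\cA^\dagger Q+Q(1-\cK)Q .
\end{equation}

Let $\tau$ be the first time at which the configuration is not regular or one of the bounds
\begin{equation}\label{eq:boot}
\max_{x,y}|U|_{xy}\leq\delta,\qquad \max_xY_x\leq\delta^3,\qquad \|\cH\|+\|\cT-\cT_s^\bo\|+\tn{\cN-\cN_s^\bo}_s\leq\delta^{1/2}
\end{equation}
fails. If there is no such time let $\tau=s_*$. For $s<\tau$ the results of Section \ref{sec:local} apply. Moreover $\tn\cN_s\leq C$, and hence by \eqref{eq:ward} and \eqref{eq:shellf}
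\begin{equation}\label{eq:Gf}
\eta^{1/2}\|G_f\|_2+\|\cA f\|_2\leq C\|f\|_{(n)},\qquad \eta^{1/2}\big(\|Z'G_f\|_2+\|G_fZ'\|_2\big)\leq C\|Z'\|_\Omega\|f\|_{(n)}
\end{equation}
for $f\in\cV_n$ and bounded $Z'$. Here we used $\|\nabla f\|_2\leq C\eps\|f\|_{(n)}$.

\begin{lemma}\label{lem:Z}
For $s<\tau$ the operator $Z$ is local, $\|Z\|\leq C$ and $\|Z\|_\Omega\leq C\delta$. More precisely $Z=Z_1+Z_2$, where $Z_1\in\cX$ and
\[
|Z_1|_{xy}\leq C\delta^2+C\sum_{|x'-x|\leq C}\sum_{y'}|U^\flat|_{x'y'},\qquad \|Z_2\|_\Omega\leq C\delta^2 .
\]
\end{lemma}

\begin{proof}
Write $Z=(\Sigma-\theta)/\gamma-\gamma^{-1}\varrho\int\E_v(\sT_{y,v}-\st_{y,v})\,dy$. Let $Z_1$ be the contribution of the free points $y$ to the integral, and use Lemma \ref{lem:local}(b) and (c). The contribution of the other points is bounded, and unchanged by multiplication with $1_\cZ$ on either side. Now use Lemma \ref{lem:negl}.
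\end{proof}

\begin{lemma}\label{lem:cons}
For $s<\tau$ we have $\varpi\cN\iota=\cE$ and
\[
\cN=1-\cK+O(\delta),\qquad \cN\iota=-\cA+O(\delta)w_n,\qquad \varpi\cN=-\cA^\dagger+w_nO(\delta).
\]
\end{lemma}

\begin{proof}
We claim that
\begin{equation}\label{eq:cons}
\cA=(\cK-1)\iota+O(\delta),\qquad \varpi\cA=-\cE+O(\delta)w_n .
\end{equation}
We have $\cA f=(\eta\,G^*fG)^\flat-((\im G)f)^\flat$ and $\|\cS\iota f-f\Gamma\|_2\leq C\|\nabla f\|_2$. By \eqref{eq:mult} the first term of $\cA f$ is $\cK\iota f$, up to an error $C\delta\|f\|_2$. By Lemma \ref{lem:local}(a) and (b) the second term is $\iota f$, up to the same error. Here we use that $f$ varies slowly on the scale $R'$, and that $\cZ$ occupies a fraction at most $C(R/R')^d$ of any cube of that size. This is the first claim.

For the second claim, up to errors $C\delta\|g\|_2\|f\|_{(n)}$ we have
\[
m_0\inn{g,\varpi\cA f}\approx\eta\tr(\bar gG^*G_f\Gamma)\approx\eta\tr(\bar gG^*G_f)=-m_0\inn{g,\cE f}.
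\]
The second step uses \eqref{eq:Gf} with $Z'=\Gamma-1$. The last uses the symmetry of the kernel $|G(x,y)|^2$.

Applying $\dagger$ to \eqref{eq:cons} gives $\cA^\dagger=\varpi(\cK-1)+O(\delta)$ and $\cA^\dagger\iota=-\cE+w_nO(\delta)$. The lemma follows by inserting these four relations into \eqref{eq:N}.
\end{proof}

\section{Error Estimates for Products of Resolvents}\label{sec:products}

In this section we improve the third bound in \eqref{eq:boot}. On $[n,n+1)$ each of $\cT,\cH,\cA,\cE$ is the sum of its initial value, a martingale, and the time integral of a drift. We treat the drifts first.

\begin{lemma}\label{lem:drift}
For $s<\tau$ the drifts of $\cT$, $\cH$, $\cA$ and $\cE$ are, in this order,
\[
(\cK-1)\cT+O(\delta),\qquad-\cH+O(\delta),\qquad \cK\cA+O(\delta)w_n,\qquad \cE-\cA^\dagger\cA+w_nO(\delta)w_n .
\]
\end{lemma}

\begin{proof}
We normalize $\|X\|_2=\|f\|_{(n)}=\|g\|_{(n)}=1$. Each quantity is $\eta$ times a quadratic expression in $G$, so its drift has three parts. The first comes from $\partial_s\eta=-\eta$, and is minus the quantity itself.

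The second part is obtained by replacing one resolvent by \eqref{eq:driftG}. By \eqref{eq:shell} and Lemma \ref{lem:Z} we have $\eta\|ZG\|+\eta\|GZ\|\leq C\delta$. Moreover
\[
[f,GZG]=G_fZG+GZG_f+G[f,Z]G,\qquad \|[f,Z]\|_*\leq C\|\nabla f\|_2\leq C\eps .
\]
By \eqref{eq:ward} and \eqref{eq:Gf} this part is $O(\delta)$ in all four cases.

The third part is obtained by replacing both resolvents by $\Delta G$ and integrating against $\nu$. Let $\tilde\cS X=\eta^{-1}\int\sT^*X\sT\,d\nu$. Lemma \ref{lem:local}(b) and (c) give
\[
\|(\tilde\cS-\cS)X\|_2\leq C\delta\|X^\flat\|_2+C\|(X1_\cZ)^\flat\|_2 .
\]
By \eqref{eq:ward}, \eqref{eq:shell} and \eqref{eq:Gf} it follows that
\begin{equation}\label{eq:Stilde}
(\tilde\cS-\cS)\cT=O(\delta),\qquad(\tilde\cS-\cS)\cA=O(\delta)w_n .
\end{equation}
The optical theorem $-\im\sT=\sT^*(\im G)\sT=\sT(\im G)\sT^*$ gives
\begin{equation}\label{eq:optical}
\int\sT^*G^*G\,\sT\,d\nu=\int\sT GG^*\sT^*\,d\nu=1+\im Z .
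\end{equation}
For $\cT$ the third part is $\cT\tilde\cS\cT=\cK\cT+O(\delta)$. For $\cH$ it has norm at most $C\|\cH\|^2\leq C\delta$. For the other two quantities we insert
\begin{equation}\label{eq:three}
-[f,\Delta G]=G_f\sT G+G\sT G_f+G[f,\sT]G .
\end{equation}
For $\cA f$ the three terms contribute
\[
\cT\tilde\cS\cA f+\big(\eta\,G^*(1+\im Z)G_f\big)^\flat+(\eta\,G^*YG)^\flat,\qquad Y=\int\sT^*G^*G[f,\sT]\,d\nu .
\]
Here $\|Y\|_*\leq C\|\nabla f\|_2$. By \eqref{eq:Stilde} and \eqref{eq:Gf} the sum is $\cK\cA f+\cA f+O(\delta)$.

For $\inn{g,\cE f}$ we use \eqref{eq:three} for both $f$ and $g$. In the norm $(\eta\int\|\cdot\|_2^2\,d\nu)^{1/2}$ the first two terms of \eqref{eq:three} are bounded, and the last is $O(\eps)$. So we may drop the last term. By \eqref{eq:optical} and \eqref{eq:Gf} each of the two diagonal products contributes $\inn{g,\cE f}+O(\delta)$. The two mixed products are equal, as one sees by transposing inside the trace. Since $\eta\,GG_g^*=-\overline{\eta\,G^*G_g}$, each of them contributes
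\[
\frac\eta{2m_0}\tr\big(G_g^*\,(\tilde\cS\cA f)\,G\big)=-\frac12\{\cA g,\cA f\}+O(\delta).
\]
Adding the three parts proves the lemma.
\end{proof}

For the martingale parts we regard $\cT,\cH,\cA,\cE$ as sesquilinear forms in two arguments $\xi_1,\xi_2$. Each argument lies in $\cX$, or in $\cV_n$ modulo constants with the norm $\|\cdot\|_{(n)}$. Let $\Phi=\Phi_{y,v}$ be the operator between these Hilbert spaces which represents the jump of one of the forms.

\begin{lemma}\label{lem:jump}
For $s<\tau$ we have
\[
\|\Phi\|\leq C\delta,\qquad \Big\|\int\Phi^*\Phi\,d\nu\Big\|+\Big\|\int\Phi\Phi^*\,d\nu\Big\|\leq C\delta^2,\qquad \int\|\Phi\|_2^2\,d\nu\leq\eps^{-C}.
\]
\end{lemma}

\begin{proof}
The last bound holds since $\|G\|_2$, $\|\Delta G\|_2$, $\dim\cV_n$ and the mass of $\nu$ are polynomially bounded in $\eps^{-1}$.

Fix $y$, and let $G^\sharp$ stand for $G$ or $G^*$. Commutators do not see constants, so we may replace $f$ by $f_y=f-f(y)$. Each form is then a linear combination of expressions
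\[
\eta\tr(X_1G^\sharp X_2G)\qquad\text{and}\qquad\tr(X_1X_2\im G),
\]
up to the order of the indices. Here $X_i$ is $X$ or $X^*$ if $\xi_i=X\in\cX$, and $f_y$ or $\bar f_y$ if $\xi_i=f\in\cV_n$. The second expression occurs only if at least one argument is a function.

Let $a_y(\xi_i)$ be the largest of the norms $\|X_iG^\sharp1_y\|_2$ and $\|1_yG^\sharp X_i\|_2$. We claim that
\begin{equation}\label{eq:ay}
\eta\int a_y(\xi)^2\,dy\leq C\|\xi\|^2,\qquad a_y(X)\leq C\|X\|_2,\qquad a_y(f)\leq C\delta\|f\|_{(n)} .
\end{equation}
The first bound follows from \eqref{eq:ward} and \eqref{eq:Gf}, using $f_yG1_y=G_f1_y+Gf_y1_y$. The second follows from $|G|_{xy}\leq C$. For the third, the Cauchy--Schwarz inequality in Fourier space gives
\[
\|f_y\|_\infty^2\leq4L^{-d}\sum_{0<\ell_n|k|\leq1}(\ell_n|k|)^{-2}\,\|f\|_{(n)}^2\leq C\ell_n^{-2}\log L\,\|f\|_{(n)}^2\leq\delta^2\eta\,\|f\|_{(n)}^2 .
\]
Here we used $d\geq2$.

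The jump of the first expression is a sum of two terms of the form
\[
\eta\tr\big(\sT^\sharp\cdot1_yG^\sharp X_i\cdot G'\cdot X_jG^\sharp1_y\big),\qquad\{i,j\}=\{1,2\},
\]
where $G'$ is $G^\sharp$ or $(G+\Delta G)^\sharp$. We have $\eta\|G'\|\leq1$. By \eqref{eq:ward}, \eqref{eq:shell} and Lemma \ref{lem:negl} we also have $\eta\|1_{\cZ_y}G'\|\leq C\delta$. For $X\in\cX$, Lemma \ref{lem:local}(a) gives
\begin{equation}\label{eq:far}
\|1_yG^\sharp X(1-1_{\cZ_y})\|_2\leq C\delta\|X\|_2 .
\end{equation}
With \eqref{eq:ay} this shows $\eta\|1_yG^\sharp X_iG'\|_2\leq C\delta\|\xi_i\|$ for both kinds of argument. The same holds with the factors reversed. Hence the jump is bounded by
\begin{equation}\label{eq:jumpbound}
C\|b_v\|_\infty\,\delta\,\min\big\{\|\xi_1\|\,a_y(\xi_2),\ a_y(\xi_1)\|\xi_2\|\big\}.
\end{equation}

The jump of the second expression is at most $C\|b_v\|_\infty a_y(\xi_1)a_y(\xi_2)$. If both arguments are functions, this gives \eqref{eq:jumpbound}. If $\xi_1=f$ and $\xi_2=X$, it gives the first alternative in \eqref{eq:jumpbound}. For the other alternative insert $1_{\cZ_y}+(1-1_{\cZ_y})$ between $X_1$ and $X_2$, and use \eqref{eq:far}. This gives the bound with $a_y(f)$ replaced by $a_y(f)+\delta^{-1}\|1_{\cZ_y}f_yG1_y\|_2$. Now
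\[
\|1_{\cZ_y}f_yG1_y\|_2\leq C\delta^2\|G_f1_y\|_2+\|(1-\Omega)G_f1_y\|_2+\|Gf_y1_y\|_2 .
\]
By \eqref{eq:shellf} the modified $a_y(f)$ still satisfies the first bound in \eqref{eq:ay}.

The lemma now follows from \eqref{eq:jumpbound}, \eqref{eq:ay} and \eqref{eq:rate}.
\end{proof}

\begin{proposition}\label{prop:products}
With probability at least $1-\eps^{N+1}$ we have, for all $s\leq\tau$,
\[
\|\cH\|+\|\cT-\cT_s^\bo\|+\tn{\cN-\cN_s^\bo}_s\leq\delta^{3/4}.
\]
\end{proposition}

\begin{proof}
Let $\hat\delta=\delta\log^2\eps$. The jump at time $\tau$ is determined by the state just before $\tau$, so Lemma \ref{lem:jump} covers it. By Lemma \ref{lem:mart}, with the stated probability the martingale parts of the four forms, started at any integer $n$ and stopped at $\min\{n+1,\tau\}$, stay below $\hat\delta$. We work on this event.

By Lemma \ref{lem:drift} the drifts of the four blocks of \eqref{eq:N} are
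\[
\cE-\cA^\dagger\cA,\qquad-Q\cK\cA,\qquad-\cA^\dagger\cK Q,\qquad Q(\cK-\cK^2)Q,
\]
up to errors of order $\delta$ in the norm $\tn\cdot_n$. By Lemma \ref{lem:cons} these are the blocks of $\cN-\cN^2$, up to errors of the same order. At an integer time the space $\cV_n$ shrinks. The old and the new operator $\cN$ both satisfy the relations of Lemma \ref{lem:cons} on the smaller space, so they differ by $O(\delta)$ in $\tn\cdot_{n+1}$.

Let $\cD=\cN-\cN^\bo$. For $s<\tau$ we have $\tn{\cD^2}_s\leq C\delta$ by \eqref{eq:boot}. We conclude that for $s\leq\tau$
\[
\cD_s=\cD_0+\int_0^s(\cD-\cN^\bo\cD-\cD\cN^\bo)\,ds'+\sum_n\mathcal R_s^{(n)},
\]
where $\mathcal R^{(n)}$ vanishes up to time $n$, is constant from time $n+1$ on, and satisfies $\tn{\mathcal R_s^{(n)}}_n\leq C\hat\delta$. By Duhamel's formula
\[
\cD_s=\mathcal P_{s,0}\cD_0+\sum_n\int_0^s\mathcal P_{s,s'}\,d\mathcal R^{(n)}_{s'} .
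\]
Integrate by parts on $[n,n+1]$. By Lemma \ref{lem:boltz}(b) each summand is $O(\hat\delta)$ in $\tn\cdot_s$. With Lemma \ref{lem:init} we get $\tn{\cD_s}_s\leq C(1+s)\hat\delta$.

In particular $\|\cK-\cK^\bo\|\leq C(1+s)\hat\delta$ for $s<\tau$. So the drift of $\cT-\cT^\bo$ is $(\cK^\bo-1)(\cT-\cT^\bo)+O((1+s)\hat\delta)$. The propagator $e^{-(s-s')}\Theta_{s,s'}$ of this equation is bounded by Lemma \ref{lem:boltz}(a). The same argument gives $\|\cT-\cT_s^\bo\|\leq C(1+s)^2\hat\delta$, and likewise $\|\cH\|\leq C\hat\delta$. Since $s\leq C|\log\eps|$, the claim follows.
\end{proof}

\section{Error Estimates for Single Resolvents}\label{sec:single}

It remains to improve the first two bounds in \eqref{eq:boot}.

\begin{proposition}\label{prop:Y}
With probability at least $1-\eps^{N+1}$ we have $\max_xY_x\leq\delta^3/2$ at time $\tau$.
\end{proposition}

\begin{proof}
Let $l\geq2$ be a large fixed integer. We estimate the drift of $\sum_xY_x^l$ for $s<\tau$. Put
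\[
\Xi_x=\eta\sum_y|G|_{xy}^2|\Delta G|_{xy}^2,\qquad \Xi_x'=\eta\sum_y|\Delta G|_{xy}^4 .
\]
The part of $\Delta Y_x$ which is linear in $\Delta G$ is bounded by $4(Y_x\Xi_x)^{1/2}$, and the rest by $C(\Xi_x+\Xi_x')$. Also $\Xi_x^2\leq Y_x\Xi_x'$. We distinguish the cases $\Xi_x'\leq Y_x$ and $\Xi_x'>Y_x$, and find that the jump of $Y_x^l$ exceeds its linear part by at most
\begin{equation}\label{eq:taylor}
C_l\big(Y_x^{l-1}(\Xi_x+\Xi_x')+(\Xi_x')^l\big).
\end{equation}
For an impurity in the cube $j$ we have $|\Delta G|_{xy}\leq C\|b_v\|_\infty\sum_{j',j''}|G|_{xj'}|G|_{j''y}$, where $j'$ and $j''$ are within bounded distance of $j$. By \eqref{eq:rate}, \eqref{eq:boot} and $|G|_{xy}\leq C$ we get
\begin{equation}\label{eq:Xiprime}
\int\Xi_x'\,d\nu\leq C\delta^3Y_x,\qquad \sum_x\int(\Xi_x')^l\,d\nu\leq C_l\delta^3\sum_xY_x^l .
\end{equation}

For the main term fix $x$, and let $p$ be the step function with values $p_y=\sum_{|y'-y|\leq C}|G|_{xy'}^2$. Then $\eta\|p\|_*^2\leq CY_x$ and $\eta\|p\|_1\leq C$, and
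\[
\int\Xi_x\,d\nu\leq C\eta^2\sum_{j,y}p_j|G|_{jy}^2\,p_y=C\eta^2\tr(pG^*pG).
\]
By \eqref{eq:mult} and \eqref{eq:boot} we may replace $\eta\tr(pG^*pG)$ by $\inn{p\Gamma,\cT_s^\bo(p\Gamma)}$, with an error $C\delta^{1/2}\|p\|_*^2$. Fix a large $K$, split the frequencies at $\ell_s|k|=K$, and use Lemma \ref{lem:boltz}(a). This gives
\begin{equation}\label{eq:Xi}
\int\Xi_x\,d\nu\leq CK^{-1/2}Y_x+C_K\eta^{-1}(\ell_s^{-d}+L^{-d})\leq CK^{-1/2}Y_x+C_K\delta^4 .
\end{equation}
The last step uses $d\geq2$ and the lower bound on $\eta_*$.

The linear parts of the jumps and the motion of $z$ combine to the derivative in the direction \eqref{eq:driftG}. By \eqref{eq:ward}, \eqref{eq:shell} and Lemma \ref{lem:Z} we have $|\eta GZG|_{xy}\leq C\delta$ and $\eta\sum_y|\eta GZG|_{xy}^2\leq C\delta^2$. By H\"older's inequality this derivative of $Y_x$ is at most $C\delta Y_x^{3/4}$. Finally $\partial_s\eta=-\eta$ contributes $-lY_x^l$.

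Choose $K$ large depending on $l$. By \eqref{eq:taylor}--\eqref{eq:Xi} and Young's inequality the drift of $\sum_xY_x^l$ is at most $C_lL^d\delta^{4l}$. With Lemma \ref{lem:init} we obtain $\E\sum_xY_x(\tau)^l\leq C_l(1+s_*)L^d\delta^{4l}$. For large $l$ the claim follows from Markov's inequality.
\end{proof}

The drift of $U$ is linear in $U$, and it acts for a time of order $|\log\eps|$. The bound on $\cH$ shows that this feedback is small.

\begin{proposition}\label{prop:U}
With probability at least $1-\eps^{N+1}$ we have $\max_{x,y}|U|_{xy}\leq\delta/2$ at time $\tau$.
\end{proposition}

\begin{proof}
Let $s<\tau$. We have $\sF G=A_1G-M^R$ with $A_1=1+M^R(V+E-z)$, and $\|A_1\|_{\rm row}\leq C$ by Lemma \ref{lem:A}. So the rows of $\sF G$, and the columns of its transpose $G\sF$, inherit the bounds for $G$:
\begin{equation}\label{eq:FG}
\eta\|\chi_x\sF G\|_2^2\leq C,\qquad \eta\sum_j|\sF G|_{xj}^4\leq C\delta^3,\qquad \eta^{1/2}\|Z_2G\sF\chi_y\|\leq C\delta^2 .
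\end{equation}
The jump of $\chi_xU\chi_y$ is $-\chi_x\sF G\sT G\sF\chi_y$. Its Hilbert--Schmidt norm is at most $C\delta^2$ by Lemma \ref{lem:local}(a). The $\nu$-integral of the squared norm is at most $C\delta^3$ by \eqref{eq:rate} and \eqref{eq:FG}. Apply Lemma \ref{lem:mart} on each unit time interval, regarding a vector as an operator defined on $\mathbb C$. With the stated probability the martingale parts of all blocks stay below $\delta^{3/2}|\log\eps|^3$ up to time $\tau$.

By Lemma \ref{lem:Z} and \eqref{eq:FG} the drift of $U$ is $\eta\sF GZ_1G\sF$, up to blocks of size $C\delta^2$. For $X\in\cX$ let $\|X\|_{[l]}$ be the $\ell^l$-norm of the numbers $|X|_{xy}$. By \eqref{eq:FG},
\begin{equation}\label{eq:linf}
|\eta\sF GXG\sF|_{xy}\leq C\|X\|_{[\infty]}\quad\text{for all }x,y .
\end{equation}
Let $\cH'X=(\eta\sF GXG\sF)^\flat$. The blocks of $(\cH'-\cH)X$ are bounded by
\[
\eta\|\chi_x(\sF-1)GX\|_2\|G\sF\chi_y\|+\eta\|\chi_xG\|\,\|XG(\sF-1)\chi_y\|_2 .
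\]
Hence $\|\cH'\|\leq\|\cH\|+C\delta^2\leq2\delta^{1/2}$, by \eqref{eq:shell} and Lemma \ref{lem:negl}. Interpolating this with \eqref{eq:linf} by the Riesz--Thorin theorem gives
\[
\|\cH'X\|_{[l]}\leq C\delta^{1/l}\|X\|_{[l]},\qquad 2\leq l<\infty .
\]
Fix $l$, independent of $\eps$, such that $L^{d/l}\leq\delta^{-1/10}$. By Lemmas \ref{lem:Z} and \ref{lem:init}, for $s\leq\tau$,
\[
\|U_s^\flat\|_{[l]}\leq C\delta^{7/5}|\log\eps|^3+C\delta^{1/l}\int_0^s\|U_{s'}^\flat\|_{[l]}\,ds' .
\]
Since $\delta^{1/l}s_*\to0$, Gr\"onwall's inequality gives $\|U^\flat_s\|_{[\infty]}\leq\delta^{4/3}$. By \eqref{eq:linf} every block of the drift of $U$ is then $O(\delta^{4/3})$. Integrating over $[0,\tau]$ proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
With probability at least $1-\eps^N$ no weight has been truncated, the final configuration is regular, and Propositions \ref{prop:products}, \ref{prop:Y} and \ref{prop:U} apply. Then all intermediate configurations are regular, and the inequalities \eqref{eq:boot} are strict at time $\tau$. By right continuity $\tau=s_*$. Now (a) follows from regularity and Lemma \ref{lem:local}(a), and (b) is part of \eqref{eq:boot}. For (c) note that $f\Gamma$ corresponds to $f\otimes e^{ik\cdot r/2}\Gamma(r)$, and that $J(e^{ik\cdot r/2}\Gamma)=1+O(|k|)$. So (c) follows from (b) and \eqref{eq:mult}.
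\end{proof}

\appendix

\section{A Martingale Inequality}

The following lemma is a version of the matrix Bernstein inequality of Ahlswede and Winter \cite{AW02}, with the dimension replaced by a trace as in \cite{Min17}.

\begin{lemma}\label{lem:mart}
Let $\mathcal M_s$, $0\leq s\leq1$, be the integral of a predictable function $\Phi$ against a compensated Poisson process of finite intensity $ds\,d\nu_s$. Suppose that $\Phi$ takes values in the Hilbert--Schmidt operators between two Hilbert spaces, and that for constants $\beta,K>0$
\[
\|\Phi\|\leq\beta,\qquad\Big\|\int\Phi^*\Phi\,d\nu_s\Big\|,\ \Big\|\int\Phi\Phi^*\,d\nu_s\Big\|\leq\beta^2,\qquad\int\|\Phi\|_2^2\,d\nu_s\leq K\beta^2 .
\]
Then $\mathbf P(\sup_s\|\mathcal M_s\|>\beta x)\leq2eK/(\cosh x-1)$ for $x>0$.
\end{lemma}

\begin{proof}
Let $\beta=1$. Passing to $\left(\begin{smallmatrix}0&\Phi\\\Phi^*&0\end{smallmatrix}\right)$ we may assume that $\Phi$ is self-adjoint, at the cost of doubling $K$. Let $\phi(A)=\tr(\cosh A-1)$. The Golden--Thompson inequality and $e^{\pm\Phi}\leq1\pm\Phi+\Phi^2$ give
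\[
\phi(A+\Phi)-\phi(A)-\tr(\Phi\sinh A)\leq\tr(\Phi^2\cosh A)
\]
for Hermitian matrices, and by approximation for Hilbert--Schmidt operators. The $\nu_s$-integral of the right side is at most $\phi(A)+2K$. So $e^{-s}(\phi(\mathcal M_s)+2K)$ is a positive supermartingale, and the maximal inequality applies.
\end{proof}

\section{Estimates of the Free Resolvent}

Let $\re z$ lie in a compact subset of $(0,\infty)$ and let $0\leq\im z\leq1$. On $\R^d$ the kernels of $M(z)$ and $\partial_zM(z)=M(z)^2$ are locally square integrable. They are explicit for $d=3$ and given by Hankel functions for $d=2$. For $|y|\geq1$ one has
\begin{equation}\label{eq:asym}
M(z)(y)=c(z)\,|y|^{-\frac{d-1}2}e^{i\sqrt z|y|}\big(1+O(|y|^{-1})\big),\qquad \kappa\,|S|\,|c(E)|^2=m_0,
\end{equation}
where $c$ is smooth and $|S|$ is the area of the sphere. For $j=0,1$,
\begin{equation}\label{eq:free}
|\partial_z^jM(z)|_{xy}\leq C(1+|x-y|)^{j-\frac{d-1}2}e^{-c\im z\,|x-y|}.
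\end{equation}
On the torus we use only $\im z\geq c\eps$. Since $L\geq\eps^{-2}$, periodization causes errors smaller than any power of $\eps$.

\begin{lemma}\label{lem:init}
At $s=0$ we have $|U|_{xy}\leq C\delta^2$, $Y_x\leq\delta^4$, and
\[
\|\cH\|+\|\cT-\cT_0^\bo\|+\tn{\cN-\cN_0^\bo}_0\leq C\eps^{1/4}.
\]
\end{lemma}

\begin{proof}
At $s=0$ we have $G=M:=M(z_0)$, with $\im z_0=\eta_0$ and $|z_0-E|\leq C\eps^{1/2}$. By \eqref{eq:free} we have $Y_x\leq C\eps|\log\eps|$. Also $|M-M^R|_{xy}\leq CR^{-1/2}$: use $j=1$ for $|x-y|\leq R$ and $j=0$ otherwise. Since $M=M^R+\vartheta\sF M^R+\vartheta^2U$ with $\vartheta=1+o(1)$, the bound on $U$ follows.

For $|h|\leq2r_0$ let $n_h(y)=\eta_0\overline{M(y+h/2)}M(y-h/2)$. We have $2\im\sqrt{z_0}=\ell_0^{-1}(1+O(\eps^{1/2}))$. By \eqref{eq:asym},
\begin{equation}\label{eq:nh}
\int\Big|n_h(y)-\frac{m_0\,e^{-|y|/\ell_0}}{\ell_0|S|\,|y|^{d-1}}\,e^{-i\kappa h\cdot y/|y|}\Big|\,(1+|y|)^j\,dy\leq C\eps^{1/2}\ell_0^j,\qquad j=0,1,2 .
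\end{equation}
The fibres of $\cT$, $\cA$ and $\cE$ are given by
\begin{gather*}
\cT(k)(r,r')=\int n_{r'-r}(y)e^{ik\cdot y}\,dy,\qquad \cA(k)(r)=\int n_{-r}(y)\big(e^{ik\cdot y}-e^{-ik\cdot r/2}\big)\,dy,\\
\cE(k)=m_0^{-1}\int n_0(y)(1-\cos k\cdot y)\,dy .
\end{gather*}
Insert \eqref{eq:nh} and use polar coordinates. The radial integral produces $\sr_0=(1-i\ell_0\omega\cdot k)^{-1}$. With $q=\ell_0|k|$ we find $\cT=\cT_0^\bo+O(\eps^{1/2})$, and for $q\leq1$
\[
\cA=-\cN_0^\bo\iota+O(\eps^{1/2}q),\qquad \cE=\varpi\cN_0^\bo\iota+O(\eps^{1/2}q^2).
\]
Since $\overline{\sr_0(-\omega)}=\sr_0(\omega)$, also $\cA^\dagger=-\varpi\cN_0^\bo+O(\eps^{1/2}q)$. Lemma \ref{lem:boltz}(a) and $\|\cS(k)-\cS(0)\|\leq C\min\{1,|k|\}$ give $\cK=\cK_0^\bo+O(\eps^{1/2})$. This proves the bounds on $\cT$ and $\cN$.

Finally, by \eqref{eq:asym} the kernel of $\cH(k)$ is bounded by
\[
C\eps|\log\eps|+C\eps\int_S\frac{d\omega}{\eps+|2\re\sqrt{z_0}+\omega\cdot k|}.
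\]
The set of $\omega$ with $|2\re\sqrt{z_0}+\omega\cdot k|\leq\eps^{1/2}$ is empty for $|k|\leq\kappa$, and has measure at most $C\eps^{1/4}$ otherwise. Hence $\|\cH\|\leq C\eps^{1/4}$.
\end{proof}

\end{document}
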